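\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\CF}{\mathcal F}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A power saving in the second moment of $\GL(n+1)\times\GL(n)$ $L$-functions}
\author{Claude}
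\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n\ge2$ and a cusp form $\pi$ of level one on $\PGL(n+1)$. Summing over all cusp forms $\sigma$ of level one on $\PGL(n)$ with archimedean parameters at most $T$, we prove that
$$\sum_\sigma|L(1/2+it,\pi\times\sigma)|^2\ll_\pi T^{n(n+1)/2-\delta}$$
for $|t|\le T$, with an explicit $\delta=\delta(n)>0$. The entire moment is therefore smaller, by a power, than the convexity bound for one generic term. For $n=2$ this improves on the bound $T^{3+\eps}$ given by the spectral large sieve.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction and statement of result}

A mean square of $L$-functions is usually within reach when the family has at least as many members as the square root of the conductor. For a thinner family it is hard to save any power over that square root, since such a saving contains a subconvex bound for every member. The model case is $\GL(2)\times\GL(1)$. For a holomorphic cusp form $f$ of level one and $1\le M\le T$, the work of Good \cite{Good} gives
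$$\int_{T}^{T+M}|L(\tfrac12+it,f)|^2dt\ll_{f,\eps}T^\eps(M+T^{2/3}).$$
The conductor here is $T^2$, and the moment falls below $T$ as soon as the interval is shortened by a power.

In the next case one fixes a Hecke--Maass cusp form $\pi$ for $\SL_3(\Z)$ and averages over the Hecke--Maass cusp forms $u_j$ for $\SL_2(\Z)$. There are about $T^2$ of them with spectral parameter $t_j\le T$, and the conductors go up to $T^6$. The approximate functional equation and the spectral large sieve give
\begin{equation}\label{largesieve}
\sum_{t_j\le T}|L(\tfrac12,\pi\times u_j)|^2\ll_{\pi,\eps}T^{3+\eps}.
\end{equation}
Answering a question of Venkatesh, Young \cite{Young} showed that a long integral can be inserted at no cost:
$$\int_{-T^{1-\eps}}^{T^{1-\eps}}\sum_{\substack{T<t_j\le 2T\\ u_j\text{ even}}}|L(\tfrac12+it,\pi\times u_j)|^2dt\ll_{\pi,\eps}T^{3+\eps}.$$
He explains there that the conductors are too large to treat the central point itself, and that shrinking the family needs a further source of cancellation. Individual values have since been bounded beyond convexity, by Li \cite{Li} for self-dual $\pi$ and by Munshi \cite{Munshi}, Kumar \cite{Kumar} and Huang \cite{Huang} in general. A recent preprint of Han \cite{Han} gives $L(\frac12,\pi\times u_j)\ll t_j^{9/7+\eps}$. These bounds do not improve \eqref{largesieve}, which to our knowledge has remained the best estimate for this moment.

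In higher rank, second moments have been treated for $\GL(n)\times\GL(n)$ by Blomer \cite{Blomer} and Jana \cite{Jana}, and for $\GL(n+1)\times\GL(n)$ with the average on the \emph{larger} group by Yang \cite{Yang} and Jana--Nunes \cite{JN}. For the average on the smaller group, Diaconu, Garrett and Goldfeld \cite{DGG} found a spectral identity, whose weights are difficult to evaluate. Nelson and Venkatesh \cite{NV} used Ratner's theorem to evaluate the analogous full average on compact quotients of orthogonal and unitary groups. Their result has no rate, and they expected an effective form of Ratner's theorem to lead to subconvexity. Nelson later proved subconvex bounds by amplification, for anisotropic unitary groups \cite{Nelson1} and for standard $L$-functions \cite{Nelson2}.

\subsection{Statement of Results and Methodology}

Throughout, we write
$$n\ge2,\qquad d=n+1,\qquad D=\tfrac12n(n+1).$$
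Let $\mathcal C_m$ be the set of cuspidal automorphic representations of $\PGL_m$ over $\mathbb Q$ that are unramified at every finite place. For $\sigma\in\mathcal C_m$ let $\alpha_\sigma=(\alpha_{\sigma,1},\dots,\alpha_{\sigma,m})$ be the infinitesimal character of $\sigma_\infty$, and put $|\alpha_\sigma|=\max_j|\alpha_{\sigma,j}|$. We fix $\pi\in\mathcal C_d$ and consider the family
$$\CF(T)=\{\sigma\in\mathcal C_n:|\alpha_\sigma|\le T\}.$$
Neither $\pi$ nor $\sigma$ is assumed to be self-dual, tempered, or spherical at infinity. All $L$-functions are taken without their archimedean factors. For $\sigma\in\CF(T)$ and $|t|\le T$, the conductor of $L(\frac12+it,\pi\times\sigma)$ is $O(T^{2D})$, so convexity bounds its square by $T^{D+\eps}$.

\begin{Theorem}\label{ThmShort}
Let $T\ge2$, $|t_0|\le T$ and $T^{3/4}\le M\le T$. Then
$$\int_{t_0-M}^{t_0+M}\sum_{\sigma\in\CF(T)}|L(\tfrac12+it,\pi\times\sigma)|^2dt\ll_{\pi,\eps}T^{D+\eps}\Big(\frac MT\Big)^{1/(200d^{15})}.$$
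\end{Theorem}

A value of an $L$-function is controlled by its mean square nearby (Lemma \ref{PointLemma}), so the integral can be removed.

\begin{Theorem}\label{ThmMain}
Let $\delta=1/(1000d^{15})$. For $T\ge2$ and $|t|\le T$ we have
$$\sum_{\sigma\in\CF(T)}|L(\tfrac12+it,\pi\times\sigma)|^2\ll_\pi T^{D-\delta}.$$
In particular, for $n=2$, with $H_k$ the set of Hecke cusp forms of weight $k$ for $\SL_2(\Z)$,
$$\sum_{t_j\le T}|L(\tfrac12,\pi\times u_j)|^2+\sum_{k\le T}\sum_{f\in H_k}|L(\tfrac12,\pi\times f)|^2\ll_\pi T^{3-\delta}.$$
\end{Theorem}

\begin{Corollary}\label{Cor}
For all $\sigma\in\mathcal C_n$ and $t\in\R$ we have $L(\frac12+it,\pi\times\sigma)\ll_\pi(2+|t|+|\alpha_\sigma|)^{(D-\delta)/2}$.
\end{Corollary}

This is subconvex when all the $|\alpha_{\sigma,j}+it|$ are comparable with $|t|+|\alpha_\sigma|$, for instance in the $t$-aspect. For $n=2$ the individual bounds quoted above are much stronger. For $n\ge3$ the corollary is not covered by the results quoted above. Our $\delta$ is very small, and we have not tried to optimize it.

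We use neither amplification nor a trace formula. The moment is bounded by the integral of a lattice point counting function against the mass $|\phi|^2$ of one vector $\phi\in\pi$. This step follows the positivity method of Bernstein and Reznikov \cite{BR}, and the counting function is a Poincar\'e series of the kind introduced in \cite{DGG}. An exact identity (Lemma \ref{IdentityLemma}) replaces the asymptotic analysis of the archimedean weights.

From \cite{NV} we take the idea of choosing $\phi$ microlocalized at a regular nilpotent element and averaging over its unipotent centralizer. Our main observation is that an upper bound for a thin family does not require this flow to equidistribute. It is enough that its orbits avoid a neighbourhood of a hypersurface. We prove this by a short form of the linearization method of Dani and Margulis \cite{DM} (see \cite{LMMS} for a general effective version), based on the non-divergence theorem of Kleinbock and Margulis \cite{KM}. A second difficulty is that the quotient is not compact, and in the trivial bound each dyadic range of heights contributes equally. We gain a power there by showing that lattices with two independent short vectors carry little mass.

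\subsection*{Notations}
We write $e(x)=e^{2\pi ix}$. Implied constants may depend on $\pi$, on $\eps$, and on fixed parameters such as $A$ and $k$. The value of $\eps>0$ may vary from line to line, and $T$ is always large. The symbol $|\cdot|$ is the Euclidean norm on vectors, on matrices and on their exterior powers. The matrix units are $e_{jk}$, and the standard row vectors are $\mathbf e_j$.

Let $G=\PGL_d(\R)$, $\Gamma=\PGL_d(\Z)$ and $\fg=\mathfrak{gl}_d(\R)$. We embed $H=\GL_n(\R)$ in $G$ by $h\mapsto\diag(h,1)$ and put $\Gamma_H=\GL_n(\Z)$. In $\GL_m(\R)$, let $N_m$ be the upper unipotent group and $Q_m$ the lower triangular group with positive diagonal. Put
$$a(y)=\diag(y^n,\dots,y,1),\qquad p(x)=\begin{pmatrix}1_n&x\\0&1\end{pmatrix}\quad(x\in\R^n),\qquad \tau=\sum_{j=1}^ne_{j+1,j}.$$
The centralizer of $\tau$ in $G$ is the abelian group $U=\{\exp(c_1\tau+\dots+c_n\tau^n)\}$, with Haar measure $dc_1\cdots dc_n$. For $R\ge1$ let $U_R$ be the box $|c_j|\le R^j$, of volume $2^nR^D$, and let $\nu_R$ be the uniform probability measure on it. An element of $U_R$ has the form $\sum_{j=0}^nb_j\tau^j$ with $b_j\ll R^j$.

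We identify $X=\Gamma\backslash G$ with the space of lattices $\Lambda=\Z^dg$ of row vectors, where $|\det g|=1$. The dual lattice $\Lambda^*=g^{-1}\Z^d$ consists of column vectors, and $\CL(\Lambda)=g^{-1}M_d(\Z)g$ is a lattice of covolume one in $\fg$. The successive minima are $\lambda_1\le\dots\le\lambda_d$, and
$$\hgt(\Lambda)=\max\{1,\lambda_1(\Lambda)^{-1},\lambda_1(\Lambda^*)^{-1}\}.$$
The number of non-zero points of $\Lambda$ in a set $\CB$ is $\CN(\Lambda,\CB)$. For a measure $\mu$ on $X$, we write $\mu*\nu_R$ for the image of $\mu\times\nu_R$ under $(\Lambda,u)\mapsto\Lambda u$.

Finally, let $g^\iota=w_0\,{}^tg^{-1}w_0$, where $w_0$ is the antidiagonal permutation matrix. Then $\Lambda^\iota$ is isometric to $\Lambda^*$, and $\iota$ interchanges $\pi$ and $\tilde\pi$. It preserves $\nu_R$, because $w_0\,{}^t\tau w_0=\tau$.

\section{Sketch of Proof}

In this section we take $t_0=0$ and ignore factors of $T^\eps$. Write $\omega=M/T$, and let $\mathcal M$ be the left side of Theorem \ref{ThmShort}.

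\subsection{Reduction to a counting function}
Take a unit vector $\phi\in\pi$ on which each $Y\in\fg$ acts approximately by the scalar $2\pi iT\tr(Y\tau)$. The $L^2$-norm of $p(x)\phi$ on $\Gamma_H\backslash H$ dominates a weighted second moment. The integral of the weight over $x\in\R^n$ is the same for every $(\sigma,t)$ and has size $T^{-D}$. For our family most of it comes from $x\ll1$, $x_n\ll\omega$. Unfolding gives
$$\mathcal M\ll T^D\int_X\Theta\,|\phi|^2,$$
where $\Theta(\Lambda)$ counts the rank one idempotents $E\in\CL(\Lambda)$ with $|E|\ll1$ and $\tr(E\tau)\ll\omega$. The same holds for $u\phi$ whenever $u\in U$ is bounded by a small power of $T$, so we may average over such $u$.

\subsection{The cusp}
Trivially $\Theta\ll\hgt^d$, and Rankin--Selberg theory shows that the set $\hgt\ge K$ has mass $O(K^{-d})$. This gives exactly $\mathcal M\ll T^D$. If $\lambda_2$ is much larger than $\lambda_1$, the condition $\tr(E\tau)\ll\omega$ usually reduces $\Theta$. If instead there are two short vectors, the flow of $U$ turns a combination of them into a much shorter vector. Such lattices must therefore have smaller mass.

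\subsection{The bulk}
The idempotents met along a long piece of a $U$-orbit lie so close to a hyperplane that they span a proper rational subspace of $\fg$. By non-divergence, either they are met rarely or some rational subspace is nearly fixed by $U$. In the second case a diagonal element moves $\Lambda$ high into the cusp, and this again has small mass. Altogether we save a power of $\omega$.

\section{Preliminaries on automorphic forms}

Let $V$ be the space of smooth vectors of $\pi_\infty$, realized in $L^2(X)$, with $G$ acting by right translation. Let $\CS_k(\phi)$ be the sum of the norms $\|Y_1\cdots Y_j\phi\|$ over $0\le j\le k$ and matrix units $Y_1,\dots,Y_j$. By the Sobolev inequality and the rapid decay of cusp forms \cite[\S I.2]{MW}, for every $A$ there is a $k$ such that
\begin{equation}\label{decay}
\phi(\Lambda)\ll\hgt(\Lambda)^{-A}\CS_k(\phi)\qquad(\phi\in V).
\end{equation}
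Since $\hgt(\Gamma h)\ge|\det h|^{\pm1/d}$ for $h\in H$, it follows that for some $k$
\begin{equation}\label{restriction}
\int_{\Gamma_H\backslash H}|\phi(h)|^2dh\ll\CS_k(\phi)^2.
\end{equation}

\subsection{The Kirillov model and the period inequality}
Let $\psi_T(\mathbf n)=e(T\sum_j\mathbf n_{j,j+1})$ for $\mathbf n\in N_m$. The $\psi_{\pm T}$-Whittaker model of an irreducible generic unitary representation of $\GL_m(\R)$ has the following two properties.
\begin{enumerate}
\item The integral $\|W\|^2=\int_{N_{m-1}\backslash\GL_{m-1}(\R)}|W(\diag(h,1))|^2dh$ converges and defines an invariant norm \cite{JS,Baruch}.
\item Every smooth $\psi_{\pm T}$-equivariant function on $\GL_{m-1}(\R)$ with compact support modulo $N_{m-1}$ is the restriction of a unique $W$ \cite[Proposition 5]{Jacquet}. In particular, the completion of the model is the whole space of equivariant $L^2$-functions.
\end{enumerate}
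For $\phi\in V$ let $W^1_\phi$ be its $\psi_1$-Whittaker coefficient. Let $W_\phi(g)$ be the positive multiple of $W^1_\phi(a(T)g)$ with $\|W_\phi\|=\|\phi\|$. It lies in the $\psi_T$-model. For $\sigma\in\mathcal C_n$ and $t\in\R$, choose an orthonormal basis $(W_j)$ of smooth vectors in the $\psi_{-T}$-model of $\sigma_\infty\otimes|\det|^{it}$. When $W_\phi|_H$ has compact support modulo $N_n$, we define the sequence
$$\ell_{\sigma,t}(\phi)=\Big(\int_{N_n\backslash H}W_\phi(h)W_j(h)\,dh\Big)_j$$
and write $\|\ell_{\sigma,t}(\phi)\|$ for its $\ell^2$-norm.

\begin{Lemma}\label{PeriodLemma}
For such $\phi$ we have
$$\sum_{\sigma\in\CF(T)}\int_\R|L(\tfrac12+it,\pi\times\sigma)|^2\|\ell_{\sigma,t}(\phi)\|^2dt\ll T^{D-n+\eps}\int_{\Gamma_H\backslash H}|\phi(h)|^2dh.$$
\end{Lemma}

\begin{proof}
Let $\Psi\in\sigma$ be a cusp form on $\Gamma_H\backslash H$ with $\psi_{-1}$-Whittaker coefficient $W^1_\Psi$. Rankin--Selberg theory \cite{JS,Cogdell} gives, with positive constants $c_n,c_n'$ depending only on the measures,
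\begin{align*}
\int_{\Gamma_H\backslash H}\phi\,\Psi|\det|^{it}&=c_nL(\tfrac12+it,\pi\times\sigma)\int_{N_n\backslash H}W^1_\phi W^1_\Psi|\det|^{it},\\
\|\Psi\|^2&=c_n'\,\|W^1_\Psi\|^2\operatorname*{Res}_{s=1}L(s,\sigma\times\tilde\sigma).
\end{align*}
The residue is $O(T^\eps)$ by a theorem of Xiannan Li \cite{XLi}.

Left translation by $\diag(T^m,\dots,T)$ multiplies integrals over $N_m\backslash\GL_m(\R)$ by $\delta_m=T^{(m^3-m)/6}$. So the passage to the characters $\psi_{\pm T}$ multiplies the local integral by $\delta_n$ and the two norms by $\delta_n^{1/2}$ and $\delta_{n-1}^{1/2}$. After renormalizing, the square of the local integral has been multiplied by $\delta_n/\delta_{n-1}=T^{D-n}$. The lemma now follows from Plancherel's theorem in $\log|\det h|$ and Bessel's inequality on $\PGL_n(\Z)\backslash\PGL_n(\R)$.
\end{proof}

\subsection{The mass of short vectors}
Call a probability measure on $X$ \emph{admissible} if it is an average of measures $|\phi(\Lambda)|^2d\Lambda$, where $\phi$ runs over unit vectors of $\pi$ or $\tilde\pi$ satisfying $\CS_k(\phi)\ll_kT^k$ uniformly. If $\mu$ is admissible, so is its image $\mu^\iota$.

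\begin{Lemma}\label{SiegelLemma}
Let $\mu$ be admissible. Then $\int\hgt^{2d}d\mu\ll T^B$ for a constant $B\ge1$. If $\CB$ is a symmetric convex body lying between the balls of radii $T^{-A}$ and $T^A$ about the origin, then
\begin{equation}\label{siegel}
\int_X\CN(\Lambda,\CB)\,d\mu(\Lambda)\ll T^\eps\vol\CB.
\end{equation}
In particular, if $|\det g|=1$, $|g|\le T^A$ and $T^{-A}\le K\le T^A$, then
\begin{equation}\label{tail}
\mu\{\Lambda:\hgt(\Lambda g)\ge K\}\ll T^\eps K^{-d}.
\end{equation}
\end{Lemma}

\begin{proof}
We may assume that $\mu=|\phi|^2d\Lambda$. The first claim follows from \eqref{decay}. In \eqref{siegel} we may replace $\CB$ by an ellipsoid of comparable volume. After translating $\phi$, we may assume that $\CB$ is a ball of radius $r=T^{O(1)}$ and that $\CS_k(\phi)\ll T^{O(k)}$.

Let $\mathcal E(\Lambda,s)=\sum_{0\ne v\in\Lambda}|v|^{-ds}$. For real $s>1$, the Rankin--Selberg unfolding gives
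$$\int_X|\phi|^2\mathcal E(\cdot,s)=c\,L(s,\pi\times\tilde\pi)J(s),\qquad J(s)=\int_{\mathrm O(d)}\int_{N_n\backslash H}|W^1_\phi(h\kappa)|^2|\det h|^{s-1}dh\,d\kappa,$$
with a constant $c>0$. We have $J(1)\ll1$ by the invariance of the norm. Since $\mathcal E(\cdot,2)\ll\hgt^{2d}$, we have $J(2)\ll T^{O(1)}$ by \eqref{decay}. H\"older's inequality gives $J(1+\eps)\ll T^{O(\eps)}$. As $\CN(\Lambda,\CB)\le r^{d(1+\eps)}\mathcal E(\Lambda,1+\eps)$, this proves \eqref{siegel}. Applying it to $\mu$ and $\mu^\iota$ gives \eqref{tail}.
\end{proof}

\subsection{From a short integral to a point}
Inequalities of the next kind go back to Good \cite{Good}; see \cite[\S3.2]{ALM} for $\GL(3)$. We give a proof that is uniform in $\sigma$.

\begin{Lemma}\label{PointLemma}
For $\sigma\in\CF(T)$, $|t_0|\le T$ and any $A>0$,
$$|L(\tfrac12+it_0,\pi\times\sigma)|^2\ll\log T\int_{|t-t_0|\le\log T}|L(\tfrac12+it,\pi\times\sigma)|^2dt+T^{-A}.$$
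\end{Lemma}

\begin{proof}
The function $f(z)=e^{-z^2}L(\frac12+it_0+iz,\pi\times\sigma)$ is entire. By the functional equation and the Phragm\'en--Lindel\"of principle, it is $O(T^{O(1)}e^{-|z|^2/2})$ for $|\operatorname{Im}z|\le1$. Shifting contours gives $\hat f(y)\ll T^{O(1)}e^{-2\pi|y|}$. Hence, by Cauchy--Schwarz and Plancherel,
$$|f(0)|\le\|\hat f\|_1\ll(\log T)^{1/2}\|f\|_2+T^{-A}.$$
The range $|z|>\log T$ contributes $O(T^{-2A})$ to $\|f\|_2$.
\end{proof}

\section{Preliminary lemmas}

We use the following facts about a lattice of bounded rank $m$ without further comment \cite{Cassels}. The product $\lambda_1\cdots\lambda_m$ is comparable with the covolume. There is a basis with lengths $\asymp\lambda_j$. The minima of the dual lattice are $\asymp1/\lambda_m,\dots,1/\lambda_1$. The number of points of length at most $r$ is $O(\prod_j(1+r/\lambda_j))$. In particular, by Cramer's rule,
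\begin{equation}\label{reduced}
\text{every $\Lambda\in X$ is of the form $\Z^dg$ with $|g|,|g^{-1}|\ll\hgt(\Lambda)$.}
\end{equation}

\begin{Lemma}[Non-divergence]\label{KMLemma}
Let $\Delta\subset\fg$ be a discrete subgroup, let $\rho,R\ge1$, and fix $C>0$. Suppose that every non-zero subgroup $\Delta'\subset\Delta$ satisfies
$$\sup_{u\in U_R}\operatorname{covol}(u^{-1}\Delta'u)\ge\rho^{\operatorname{rank}\Delta'}.$$
Then $\nu_R\{u:\lambda_1(u^{-1}\Delta u)\le C\}\ll\rho^{-1/(2d^3)}$.
\end{Lemma}

\begin{proof}
A function $f$ on $\R^n$ is $(C_0,\gamma)$-good if $\vol\{c\in\CB:|f(c)|<\theta\sup_\CB|f|\}\le C_0\theta^\gamma\vol\CB$ for all balls $\CB$ and all $\theta>0$. By \cite[Theorem 5.2]{KM}, the following holds for a ball $\CB$ and a continuous map $h:\R^n\to\GL_k(\R)$. Suppose that for every non-zero subgroup $\Delta'\subset\Z^k$ the function $\operatorname{covol}(h(c)\Delta')$ is $(C_0,\gamma)$-good and has supremum at least $1$ on $\CB$. Then
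$$\vol\{c\in\CB:\lambda_1(h(c)\Z^k)\le\theta\}\ll_{n,k,C_0,\gamma}\theta^\gamma\vol\CB.$$

Put $u=\exp(\sum_jR^jc_j\tau^j)$. Let $P(c)$ be the matrix whose columns are the images of a basis of $\Delta$ under $\rho^{-1}\Ad(u^{-1})$, and take $h=({}^tPP)^{1/2}$. The covolumes in question are norms of polynomial maps of degree at most $2nd^2\le2d^3$. By the Remez inequality in several variables \cite{BG}, they are $(O(1),1/(2d^3))$-good. Now take for $\CB$ the ball circumscribing $[-1,1]^n$, and $\theta=C/\rho$.
\end{proof}

Write $L_YW(g)=\frac{d}{ds}W(e^{sY}g)|_{s=0}$. The next lemma is a quantitative form of a known algebraic fact; compare \cite{Kostant,Jacquet,Nelson2}.

\begin{Lemma}\label{DiffLemma}
Let $m\ge2$, and let $W$ be a smooth function on $\GL_m(\R)$ that is left $\psi_{\pm T}$-equivariant and has infinitesimal character $\alpha$. Suppose that $\hbar=(1+|\alpha|)/T\ll1$. Then for all $j,k$ we have
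$$T^{-1}L_{e_{jk}}W=P_{jk}W,$$
where $P_{jk}$ is a non-commutative polynomial of degree at most $m$ in the operators $T^{-1}L_{e_{ab}}$ with $b\le a<m$. It depends only on $\alpha$ and $\pm T$. Its coefficients are $O(1)$, and its constant term is $\pm2\pi i\,\delta_{k,j+1}+O(\hbar)$.
\end{Lemma}

\begin{proof}
See Appendix \ref{App}.
\end{proof}

\section{Analysis in the Kirillov model}

The group $Q_n$ is an open subset of $N_n\backslash H$ of dimension $D$, and the invariant measure restricts to a right Haar measure $db$ on it. For $\xi\in C_c^\infty(Q_n)$ let $\phi[\xi]\in V$ be the vector whose Whittaker function equals $\xi$ on $Q_n$ and vanishes on $H\smallsetminus N_nQ_n$. Thus $\|\phi[\xi]\|=\|\xi\|$.

We call a differential operator on $Q_n$ \emph{semiclassical} if it has bounded order and has the form $\sum_\gamma c_\gamma(b)(T^{-1}\partial)^\gamma$ in the matrix entries, where each derivative of each $c_\gamma$ is $O(1)$ on compact sets. For $Y\in\fg$, define an operator on $V$ by
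$$\widetilde Y=T^{-1}Y-2\pi i\tr(Y\tau).$$
We call a unit vector $\phi\in V$ \emph{localized} if
\begin{equation}\label{localized}
\|\widetilde Y_1\cdots\widetilde Y_k\phi\|\ll_kT^{-k/4}|Y_1|\cdots|Y_k|\qquad\text{for all }k\ge1,\ Y_j\in\fg.
\end{equation}
This implies $\CS_k(\phi)\ll T^k$.

\subsection{Construction of localized vectors}
The use of bump functions in the Kirillov model for this purpose is due to Nelson \cite{Nelson2}.

\begin{Lemma}\label{VectorLemma}
There is a unit vector $\phi_0\in V$ such that $u\phi_0$ is localized, uniformly for $u\in U_{3R}$ and $1\le R\le T^{1/(8n)}$.
\end{Lemma}

\begin{proof}
We have $W_{Y\phi}(h)=\sum_{j,k}(hYh^{-1})_{jk}L_{e_{jk}}W_\phi(h)$. Apply Lemma \ref{DiffLemma} with $m=d$ and $\hbar\ll1/T$. The operators $P_{jk}$ differentiate only along $Q_n$, so
\begin{equation}\label{action}
\widetilde Y\phi[\xi]=\phi[\CD_Y\xi]\qquad(|Y|\le1),
\end{equation}
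where $\CD_Y$ is semiclassical with $c_0(b)=2\pi i\tr((bYb^{-1}-Y)\tau)+O(1/T)$.

Fix a non-zero bump function $\varphi$ on the space of lower triangular matrices. Let $\phi_0=\phi[\xi_0]$, where $\xi_0$ is the multiple of $\varphi(T^{1/2}(b-1))$ of norm one. In the variable $T^{1/2}(b-1)$, the coefficients of $T^{1/2}\CD_Y$ and all their derivatives are $O(1)$ on the support of $\varphi$. Hence $\phi_0$ satisfies \eqref{localized} with $T^{-k/2}$ in place of $T^{-k/4}$.

Since $u$ commutes with $\tau$, we have $\widetilde Yu=u\widetilde{Y'}$ with $Y'=u^{-1}Yu$. The lemma follows because $|Y'|\ll R^{2n}|Y|\le T^{1/4}|Y|$.
\end{proof}

Fix $\chi\in C_c^\infty(Q_n)$ with $0\le\chi\le1$ and $\chi=1$ on a neighbourhood $\mathcal O$ of the identity.

\begin{Lemma}\label{CutoffLemma}
Let $\phi$ be localized, and put $\xi=\chi W_\phi|_{Q_n}$ and $\phi^\flat=\phi[\xi]$. Then $\|\CD\xi\|\ll1$ for every semiclassical operator $\CD$, and $\CS_k(\phi-\phi^\flat)\ll T^{-A}$ for all $k$ and $A$.
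\end{Lemma}

\begin{proof}
Write $\CD$ in terms of the left invariant vector fields of $Q_n$. These act on $W_\phi$ through $\fg$, so the first claim follows from $\CS_k(\phi)\ll T^k$. By \eqref{action} it implies $\CS_k(\phi^\flat)\ll T^k$.

We claim that there is a $c>0$ with the following property. For every $h\in H\smallsetminus N_n\mathcal O$ there is a strictly upper triangular $Y\in\fg$ such that $Y'=h^{-1}Yh$ satisfies
\begin{equation}\label{separation}
|Y'|=1,\qquad|\tr(Y\tau)-\tr(Y'\tau)|\ge c.
\end{equation}
The property depends only on $N_nh$. So we may take $h=a\kappa$ with $\kappa\in\mathrm O(n)$ and $a=\diag(a_1,\dots,a_d)$ positive, $a_d=1$. For $Y=ae_{jk}a^{-1}$ with $j<k$, we have $|Y'|=1$ and
$$\tr(Y\tau)-\tr(Y'\tau)=\delta_{k,j+1}\,a_j/a_{j+1}-(\kappa\tau\kappa^{-1})_{kj}.$$
If the claim fails, all these numbers tend to zero along a sequence of $h\notin N_n\mathcal O$. Passing to a subsequence, let $\kappa$ now denote the limit of the orthogonal parts, with rows $\kappa_j$, and put $\tau'=\kappa\tau\kappa^{-1}$. Then $\tau'_{kj}=0$ for $k>j+1$, and $\tau'_{j+1,j}=\lim a_j/a_{j+1}\ge0$.

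We have $\kappa_d=\mathbf e_d$. Suppose that $\kappa_k=\mathbf e_k$ for all $k>j$. Then $\mathbf e_j=\kappa_{j+1}\tau=\sum_{k\ge j}\tau'_{j+1,k}\kappa_k$, and orthonormality forces $\tau'_{j+1,j}=1$ and $\kappa_j=\mathbf e_j$. By induction $h\to1$, which is a contradiction. This proves the claim.

For $Y,Y'$ as in \eqref{separation} we have $W_\phi(he^{sY'})=e(sT\tr(Y\tau))W_\phi(h)$. Therefore
$$|W_\phi(h)|\le(2\pi c)^{-k}\big|W_{(\widetilde{Y'})^k\phi}(h)\big|\ll\sum\big|W_{\widetilde Y_1\cdots\widetilde Y_k\phi}(h)\big|,$$
where the sum is over matrix units $Y_1,\dots,Y_k$. Squaring and integrating gives $\|\phi-\phi^\flat\|\ll T^{-k/4}$ for every $k$. Since $\fg$ acts by skew-symmetric operators, every $\phi'\in V$ satisfies $\CS_k(\phi')^2\ll\|\phi'\|\CS_{2k}(\phi')$. Taking $\phi'=\phi-\phi^\flat$ completes the proof.
\end{proof}

\subsection{The archimedean weight}
Fix $\sigma\in\CF(T)$ and $|t|\le3T$. For $\xi\in C_c^\infty(Q_n)$ and $x\in\R^n$ put
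$$Z_\xi(x)=\ell_{\sigma,t}(p(x)\phi[\xi])=\Big(\int_{Q_n}\xi(b)\,e(T(bx)_n)\,W_j(b)\,db\Big)_j.$$

\begin{Lemma}\label{IdentityLemma}
With a constant $c>0$ depending only on the measures,
$$\int_{\R^n}\|Z_\xi(x)\|^2dx=c\,T^{-n}\int_{Q_n}|\xi(b)|^2\frac{db}{\det b}.$$
\end{Lemma}

\begin{proof}
Write $b=\diag(b',1)r(y)$, where $b'\in Q_{n-1}$, $y$ is the last row of $b$, and $r(y)$ is the identity matrix with its last row replaced by $y$. Up to a constant, $db=db'\,dy/\det b$. Thus $Z_\xi(x)=\int e(Tyx)\,\mathcal G(y)\,dy$, where
$$\mathcal G(y)=\Big(\int_{Q_{n-1}}\frac{\xi(b)}{\det b}\,W_j\big(\diag(b',1)r(y)\big)\,db'\Big)_j.$$
The right translates of the $W_j$ by $r(y)$ restrict to an orthonormal basis of the equivariant $L^2$-functions on $\GL_{n-1}(\R)$. By Parseval's identity, $\|\mathcal G(y)\|^2=\int|\xi(b)|^2(\det b)^{-2}db'$. Plancherel's theorem in $x$ gives the result.
\end{proof}

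\begin{Lemma}\label{WeightLemma}
Let $\phi$ be localized. There is a constant $C_1$, independent of $T$, $\sigma$ and $t$, such that
$$\int_{\Omega(t)}\|\ell_{\sigma,t}(p(x)\phi^\flat)\|^2dx\gg T^{-n},\qquad\Omega(t)=\Big\{|x|\le C_1,\ \Big|x_n+\frac{nt}{2\pi T}\Big|\le C_1T^{-1/4}\Big\}.$$
The constants depend on $\phi$ only through those in \eqref{localized}.
\end{Lemma}

\begin{proof}
Let $\xi$ be as in Lemma \ref{CutoffLemma}. Then $\|\xi\|\asymp1$, and $\det b\asymp1$ on its support. So Lemma \ref{IdentityLemma} gives $\int\|Z_\xi\|^2\asymp T^{-n}$.

We first restrict $|x|$. Apply Lemma \ref{DiffLemma} with $m=n$ to the functions $W_j$, whose infinitesimal character is $O(T)$. It gives $(T^{-1}L_{e_{nk}}-P_{nk})W_j=0$ on $Q_n$ for $1\le k\le n$. Multiply this by $\zeta(b)e(T(bx)_n)$, with $\zeta\in C_c^\infty(Q_n)$, and integrate by parts. The vector fields occurring in $P_{nk}$ annihilate $(bx)_n$, while $L_{e_{nk}}(bx)_n=(bx)_k$. We obtain
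$$\int\zeta(b)(bx)_k\,e(T(bx)_n)W_j(b)\,db=\int(\CD_k\zeta)(b)\,e(T(bx)_n)W_j(b)\,db,$$
where $\CD_k$ is semiclassical and independent of $x$ and $j$. Take $\zeta=(b^{-1})_{lk}\,\xi$ and sum over $k$. This gives $x_lZ_\xi(x)=Z_{\xi_l}(x)$, where $\xi_l$ is supported in the support of $\chi$, and $\|\xi_l\|\ll1$ by Lemma \ref{CutoffLemma}. Hence
$$\int|x|^2\|Z_\xi(x)\|^2dx\ll T^{-n}.$$
So at least half of the mass of $\|Z_\xi\|^2$ lies in a fixed ball $|x|\le C_0$.

Next we restrict $x_n$. Let $Y_0=e_{11}+\dots+e_{nn}$, and put
\begin{equation}\label{Yx}
Y_x=p(x)^{-1}Y_0\,p(x)=Y_0+\sum_{j\le n}x_je_{jd},\qquad\text{so that}\quad\tr(Y_x\tau)=x_n.
\end{equation}
Since $W_j(zh)=z^{int}W_j(h)$ for $z>0$, we have $\ell_{\sigma,t}\circ Y_0=-int\,\ell_{\sigma,t}$. Therefore
$$\ell_{\sigma,t}(p(x)\widetilde Y_x\phi^\flat)=-2\pi i\Big(x_n+\frac{nt}{2\pi T}\Big)Z_\xi(x).$$
By \eqref{action}, the left side is $Z_{\zeta_0}(x)+\sum_jx_jZ_{\zeta_j}(x)$, where the $\zeta_j$ are supported in the support of $\chi$. We have $\|\zeta_j\|\ll T^{-1/4}$ by \eqref{localized} and Lemma \ref{CutoffLemma}. Hence
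$$\int_{|x|\le C_0}\Big|x_n+\frac{nt}{2\pi T}\Big|^2\|Z_\xi(x)\|^2dx\ll T^{-n-1/2},$$
and Chebyshev's inequality finishes the proof.
\end{proof}

\section{Main Calculations}

\subsection{Choice of parameters}
Let $\mathcal M$ denote the left side of Theorem \ref{ThmShort}, and put
$$\omega=\frac MT,\qquad\beta=\frac{nt_0}{2\pi T}.$$
By cutting the interval into $O(1)$ pieces and allowing $|t_0|\le2T$, we may assume that $T^{-1/4}\le\omega\le\omega_0$ for a small constant $\omega_0$. Set
\begin{equation}\label{parameters}
\eta=\omega^{1/(200d^{15})},\qquad S=\eta^{-3d^2},\qquad K=\eta^{-8d^3},\qquad R=\omega^{-1/(2d^3)}=\eta^{-100d^{12}}.
\end{equation}
Then $S$ is large and $S\le R\le T^{1/(8n)}$. With $\phi_0$ as in Lemma \ref{VectorLemma}, define
$$\mu_0=|\phi_0|^2d\Lambda,\qquad\mu=\mu_0*\nu_R*\nu_S.$$
By that lemma, the measures $\mu_0*\nu_R$, $\mu_0*\nu_S$ and $\mu$ are admissible.

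\subsection{Unfolding}
For a large constant $C$, let $\Theta(\Lambda)$ be the number of rank one idempotents $E\in\CL(\Lambda)$ with
\begin{equation}\label{Theta}
|E|\le C,\qquad|\tr(E\tau)-\beta|\le C\omega.
\end{equation}
The map $E\mapsto w_0\,{}^tEw_0$ shows that $\Theta(\Lambda^\iota)=\Theta(\Lambda)$.

\begin{Lemma}\label{UnfoldLemma}
If $C$ is large enough, independently of $\omega$, then $\mathcal M\ll T^{D+\eps}\int_X\Theta\,d\mu+1$.
\end{Lemma}

\begin{proof}
For $|t-t_0|\le M$, the sets $\Omega(t)$ lie in one set $\Omega=\{|x|\le C_2,\ |x_n+\beta|\le C_2\omega\}$. Let $u\in U_{3R}$ and $\phi=u\phi_0$. Apply Lemma \ref{PeriodLemma} to $p(x)\phi^\flat$, integrate over $x\in\Omega$, and use Lemma \ref{WeightLemma}. By \eqref{restriction} and Lemma \ref{CutoffLemma} we may then replace $\phi^\flat$ by $\phi$. This gives
\begin{equation}\label{beforeunfolding}
\mathcal M\ll T^{D+\eps}\int_\Omega\int_{\Gamma_H\backslash H}|\phi_0(hp(x)u)|^2dh\,dx+1.
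\end{equation}

The elements $hp(x)$ form the stabilizer in $G$ of the line $\R\mathbf e_d$, and $dh\,dx$ is a left Haar measure on it. The group $U$ acts simply transitively on the row vectors with last coordinate $1$. Hence $(h,x,u_0)\mapsto hp(x)u_0$ is an open embedding of $H\times\R^n\times U$ in $G$, and $dh\,dx\,du_0$ is the restriction of a Haar measure of $G$.

For $g=hp(x)u_0$ with $x\in\Omega$ and $u_0\in U_1$, we have $g^{-1}e_{dd}\,g=u_0^{-1}(1-Y_x)u_0$. By \eqref{Yx}, this idempotent satisfies \eqref{Theta}. Take $u=u_0u'$ in \eqref{beforeunfolding}, with $u'\in U_RU_S$, and integrate over $u_0\in U_1$. Since $\Gamma_H$ is the centralizer of $e_{dd}$ in $\Gamma$, folding $\Gamma_H\backslash G$ onto $X$ gives
$$\mathcal M\ll T^{D+\eps}\int_X\Theta(\Lambda)|\phi_0(\Lambda u')|^2d\Lambda+1.$$
Finally we average over $u'$ with respect to $\nu_R*\nu_S$, which is invariant under inversion.
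\end{proof}

We split the integral of $\Theta$ according to whether $\hgt>K$ or $\hgt\le K$.

\section{Contribution of the cusp}

\subsection{A pointwise bound}
For $\Lambda\in X$, choose a shortest non-zero vector $v=(v_1,\dots,v_d)$ with $|v_d|$ as large as possible, and put
$$F(\Lambda)=\lambda_1^{-d}\Big(\frac{\lambda_1}{\lambda_2}+\min\Big\{1,\frac{\omega\lambda_1^2}{v_d^2}\Big\}\Big).$$

\begin{Lemma}\label{CountLemma}
We have $\Theta(\Lambda)\ll\big(F(\Lambda)+F(\Lambda^\iota)\big)\log(2\hgt(\Lambda))$. In particular $\Theta\ll\hgt^{d+1}$.
\end{Lemma}

\begin{proof}
Each $E$ counted by $\Theta(\Lambda)$ is a product $w^*w$ of primitive vectors $w^*\in\Lambda^*$ and $w\in\Lambda$ with
$$ww^*=1,\qquad|w||w^*|\le C,\qquad|w\tau w^*-\beta|\le C\omega.$$

Suppose first that $w=\pm v$, say $w=v$. Then $w^*$ lies in a coset of the lattice $\Lambda^*\cap v^\perp$, which has rank $n$ and covolume $\lambda_1$. This lattice is dual to the projection of $\Lambda$ orthogonal to $v$, whose first minimum is at least $(\lambda_2^2-\lambda_1^2/4)^{1/2}\gg\lambda_2$. So it has a fundamental domain of diameter $O(1/\lambda_2)$.

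Since $v\tau=(v_2,\dots,v_d,0)$, the linear form $w^*\mapsto v\tau w^*$ has norm $|v\wedge v\tau|/|v|\ge v_d^2/\lambda_1$ on $v^\perp$. Thus $w^*$ lies in a box with $n-1$ sides $O(1/\lambda_1)$ and one side $O(\min\{1/\lambda_1,\omega\lambda_1/v_d^2\})$. Enlarging each side by $O(1/\lambda_2)$ and comparing volumes, we find $O(F(\Lambda))$ points. By symmetry, the pairs in which $\pm w^*$ corresponds to the chosen shortest vector of $\Lambda^\iota$ contribute $O(F(\Lambda^\iota))$.

The remaining pairs have $|w|\ge\lambda_2$ and $|w^*|\ge\lambda_2(\Lambda^*)$, so $\lambda_2\le|w|\ll\lambda_{d-1}$. This leaves $O(\log(2\hgt(\Lambda)))$ dyadic ranges $|w|\asymp r$. Each contains $O(\Phi(r))$ pairs, where
$$\Phi(r)=\prod_{j=1}^d(1+r/\lambda_j)(1+\lambda_j/r).$$
Since $\log\Phi$ is convex in $\log r$, we have $\Phi(r)\ll\Phi(\lambda_2)+\Phi(\lambda_{d-1})$. Now $\Phi(\lambda_2)\asymp\lambda_1^{-d}(\lambda_1/\lambda_2)^{d-2}\le F(\Lambda)$, because $d\ge3$. In the same way $\Phi(\lambda_{d-1})\ll F(\Lambda^\iota)$.
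\end{proof}

\subsection{Lattices with two short vectors}

\begin{Lemma}\label{TwoLemma}
For $T^{-A}\le r\le S^{-d}$ we have $\mu\{\lambda_2\le r\}\ll T^\eps r^dS^{-1/(2d)}$. The same holds for $\mu^\iota$.
\end{Lemma}

\begin{proof}
Both measures are admissible and have the form $\mu_1*\nu_S$ with $\mu_1$ admissible. This is all that we use. Put $\theta=S^{-1/(2d)}$ and $\rho=\theta^d=S^{-1/2}$.

By \eqref{siegel}, the lattices containing a vector $v$ with $0<|v|\le r$ and $|v_d|\le\theta r$ have mass $O(T^\eps\theta r^d)$. The group $U$ preserves the last coordinate. So it suffices to bound $\int\nu_S(\mathcal U(\Lambda))\,d\mu_1(\Lambda)$, where $\mathcal U(\Lambda)$ is the set of $u\in U_S$ such that $\lambda_2(\Lambda u)\le r$ and some $v\in\Lambda$ has $|vu|\le r$ and $|v_d|>\theta r$.

Consider the box
$$\CB_0=\{v:|v_{d-j}|\le3rS^j\text{ for }0\le j\le n\}.$$
There is a fixed dilate $\CB$ of $\CB_0$ with $\CB_0u\subset\CB$ for all $u\in U_S$, and $\vol\CB\asymp r^dS^D$. For fixed $v$, the map sending the coordinates $(c_1,\dots,c_n)$ of $u$ to $((vu)_{d-1},\dots,(vu)_1)$ is triangular with Jacobian $v_d^n$. So if $|v_d|>\theta r$, the set of $u$ with $|vu|\le r$ has volume at most $(2/\theta)^n$. Hence
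\begin{equation}\label{firstbound}
\nu_S(\mathcal U(\Lambda))\le\theta^{-n}S^{-D}\CN(\Lambda,\CB).
\end{equation}

Suppose that $u\in\mathcal U(\Lambda)$. Choose independent $v',v''\in\Lambda u$ of length at most $r$, with $|v''_d|\le|v'_d|$. By Dirichlet's theorem there are integers $a,b$ with $1\le b\le S^{1/2}$ and $|a|\le2S^{1/2}$ such that $w=av'+bv''$ has $|w_d|\le\rho r$. We also have $0<|w|\le3rS^{1/2}=3\rho rS$. Thus $w\in\rho\CB_0$ and $wu^{-1}\in\Lambda\cap\rho\CB$. This shows that $\CN(\Lambda,\rho\CB)\ge1$.

On the other hand, $\vol\CB\ll S^{D-d^2}$ is smaller than $2^d/d!$, so $\Lambda\cap\CB$ lies in a hyperplane. The section of $\CB$ by this hyperplane is covered by $O(\rho^{-n})$ translates of $\frac12\rho\CB$. Taking differences, we see that each translate contains at most $\CN(\Lambda,\rho\CB)+1\le2\CN(\Lambda,\rho\CB)$ lattice points. So \eqref{firstbound} gives, for every $\Lambda$,
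$$\nu_S(\mathcal U(\Lambda))\ll\theta^{-n}S^{-D}\rho^{-n}\CN(\Lambda,\rho\CB).$$
By \eqref{siegel}, the $\mu_1$-integral of the right side is $\ll T^\eps\theta^{-n}\rho^{d-n}r^d=T^\eps\theta r^d$.
\end{proof}

\subsection{Bounding the integral}

\begin{Lemma}\label{CuspLemma}
We have $\int_{\hgt>K}\Theta\,d\mu\ll T^\eps\eta$.
\end{Lemma}

\begin{proof}
By Lemmas \ref{SiegelLemma} and \ref{CountLemma}, the range $\hgt>T^B$ contributes $O(T^{B-(d-1)B})$, which is $O(\eta)$. In the remaining range the logarithm in Lemma \ref{CountLemma} is $O(T^\eps)$. So it suffices to bound the integral of $F$ over $K<\hgt\le T^B$ against $\mu$ and $\mu^\iota$. The argument is the same for both measures.

By \eqref{tail}, the lattices with $\lambda_1>K^{-1/2}$ contribute $O(T^\eps K^{d/2}K^{-d})$, which is acceptable. Divide the others into $O(\log T)$ ranges $r/2<\lambda_1\le r$ with $T^{-B}\le r\le K^{-1/2}$. In such a range $F\ll r^{-d}$.

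Since $r/\eta\le\eta^{4d^3-1}\le S^{-d}$, Lemma \ref{TwoLemma} shows that the lattices with $\lambda_2\le r/\eta$ have mass
$$\ll T^\eps(r/\eta)^d\eta^{3d/2}\le T^\eps\eta r^d.$$
By \eqref{siegel}, those whose chosen shortest vector has $|v_d|\le\eta r$ also have mass $O(T^\eps\eta r^d)$. The rest have mass $O(T^\eps r^d)$ and satisfy $F\ll r^{-d}(\eta+\omega\eta^{-2})\ll\eta r^{-d}$. So each range contributes $O(T^\eps\eta)$.
\end{proof}

\section{Contribution of the bulk}

\subsection{Vectors fixed by $U$}
For $1\le k\le d^2$, let $\mathcal V_k$ be the sum of the non-trivial irreducible $\SL_d(\R)$-submodules of $\bigwedge^k\fg$. Let $\mathcal V_k^U$ be the subspace annihilated by $\tau,\dots,\tau^n$.

\begin{Lemma}\label{ContractLemma}
For $y\ge1$ and $\mathbf w\in\mathcal V_k^U$ we have $|\Ad(a(y))\mathbf w|\ll y^{-1}|\mathbf w|$.
\end{Lemma}

\begin{proof}
Complete $\tau$ to an $\mathfrak{sl}_2$-triple $(\tau,\mathsf h,\tau^-)$ with $\mathsf h=\diag(-n,-n+2,\dots,n)$, so that $[\mathsf h,\tau]=2\tau$. The eigenvalues of $\mathsf h$ on $\bigwedge^k\fg$ are even integers $2m$, and $\Ad(a(y))$ acts on the corresponding eigenspace by $y^{-m}$. The space $\mathcal V_k^U$ is stable under $\mathsf h$ and is annihilated by $\tau$, so only $m\ge0$ occurs in it.

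A vector of $\mathcal V_k^U$ with $m=0$ is also annihilated by $\tau^-$. Now $\tau,\dots,\tau^n$ span the centralizer of $\tau$ in $\mathfrak{sl}_d$, which contains the highest weight vectors of all the $\mathfrak{sl}_2$-submodules of $\mathfrak{sl}_d$. Together with $\tau^-$ they therefore generate $\mathfrak{sl}_d$. So the vector is invariant under $\SL_d(\R)$, and it is zero because it lies in $\mathcal V_k$. Hence only $m\ge1$ occurs.
\end{proof}

\subsection{Avoiding the hypersurface}

\begin{Lemma}\label{AvoidLemma}
Let $y=R^{1/(2d^3)}$. For every $\Lambda\in X$, at least one of the following holds:
$$\nu_R\{u:\Theta(\Lambda u)\ne0\}\ll R^{-1/(8d^8)},\qquad\text{or}\qquad\hgt(\Lambda a(y)^{-1})\gg y^{1/(4d^2)}.$$
\end{Lemma}

\begin{proof}
The linear form $f(Y)=\tr(Y\tau)-\beta\tr Y$ on $\fg$ has norm at least $1$ and is invariant under conjugation by $U$. Suppose that $u\in U_R$ and $\Theta(\Lambda u)\ne0$. Then there is a rank one idempotent $E\in\CL(\Lambda)$ with
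$$|u^{-1}Eu|\le C,\qquad|f(E)|\le C\omega,\qquad|E|\ll R^{2n}.$$
Let $\mathfrak w$ be the real span of all these $E$, as $u$ varies. We may assume that there is at least one.

The determinant of any $d^2$ of them is an integer, because $\CL(\Lambda)$ has covolume one. In orthonormal coordinates of which the first is proportional to $f$, it is seen to be $O(\omega R^{2n(d^2-1)})$. Since $\omega=R^{-2d^3}$, it vanishes when $\omega_0$ is small. So $\mathfrak w\ne\fg$. As $\mathfrak w$ contains an element of trace one, it does not contain $\mathfrak{sl}_d$.

If the identity matrix is not in $\mathfrak w$, put $\mathfrak w_0=\mathfrak w$. Otherwise put $\mathfrak w_0=\mathfrak w\cap\mathfrak{sl}_d$, which contains the non-zero lattice vectors $dE-1$. In both cases $\mathfrak w_0$ contains neither the identity nor $\mathfrak{sl}_d$, so it contains no non-zero $\SL_d(\R)$-invariant subspace. Moreover, $\Delta=\mathfrak w_0\cap\CL(\Lambda)$ satisfies $\lambda_1(u^{-1}\Delta u)\ll1$ whenever $u\in U_R$ and $\Theta(\Lambda u)\ne0$.

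Apply Lemma \ref{KMLemma} with $\rho=y^{1/(2d^2)}=R^{1/(4d^5)}$. If its hypothesis holds, we get the first alternative. Otherwise there is a subgroup of $\Delta$, of some rank $k\ge1$, such that the exterior product $\mathbf w_0$ of a basis satisfies
$$\sup_{u\in U_R}|\Ad(u^{-1})\mathbf w_0|\le\rho^k\le y^{1/2}.$$
The span of this subgroup is not invariant, so the component of $\mathbf w_0$ in $\mathcal V_k$ is non-zero. The projection onto $\mathcal V_k$ commutes with $G$ and is defined over $\mathbb Q$, being a polynomial in the Casimir operator. Multiplying the component by a positive integer that depends only on $d$, we obtain
$$0\ne\mathbf w\in\mathcal V_k\cap{\textstyle\bigwedge^k}\CL(\Lambda),\qquad\sup_{u\in U_R}|\Ad(u^{-1})\mathbf w|\ll y^{1/2}.$$

Now $\Ad(u^{-1})\mathbf w$ is a polynomial of bounded degree in $c_1,\dots,c_n$. Its constant and linear terms therefore satisfy $|\mathbf w|\ll y^{1/2}$ and $|\tau^j\cdot\mathbf w|\ll y^{1/2}/R$, where $\tau^j$ acts as an element of $\fg$. So $\mathbf w$ is within $O(y^{1/2}/R)$ of $\mathcal V_k^U$. The norm of $\Ad(a(y))$ on $\bigwedge^k\fg$ is at most $y^{d^3}=R^{1/2}$. By Lemma \ref{ContractLemma},
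$$|\Ad(a(y))\mathbf w|\ll y^{1/2}(y^{-1}+R^{-1/2})\ll y^{-1/2}.$$
This is a non-zero vector of $\bigwedge^k\CL(\Lambda')$, where $\Lambda'=\Lambda a(y)^{-1}$. By \eqref{reduced}, every such vector has norm $\gg\hgt(\Lambda')^{-2d^2}$. This gives the second alternative.
\end{proof}

\subsection{Bounding the integral}

\begin{Lemma}\label{BulkLemma}
We have $\int_{\hgt\le K}\Theta\,d\mu\ll T^\eps\eta$.
\end{Lemma}

\begin{proof}
Since $U$ is abelian, $\mu=(\mu_0*\nu_S)*\nu_R$. Apply Lemma \ref{AvoidLemma}, and use \eqref{tail} for the measure $\mu_0*\nu_S$ to bound the mass of the second alternative. We get
$$\mu\{\Theta\ne0\}\ll R^{-1/(8d^8)}+T^\eps y^{-1/(4d)}\ll T^\eps R^{-1/(8d^8)}\le T^\eps\eta^{12d^4}.$$
In the range $\hgt\le K$, Lemma \ref{CountLemma} gives $\Theta\ll K^{d+1}=\eta^{-8d^3(d+1)}\le\eta^{-11d^4}$, because $d\ge3$. The lemma follows.
\end{proof}

\section{Final Bound}

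Combining Lemmas \ref{UnfoldLemma}, \ref{CuspLemma} and \ref{BulkLemma} with \eqref{parameters}, we get
$$\mathcal M\ll T^{D+\eps}\eta+1\ll T^{D+\eps}\Big(\frac MT\Big)^{1/(200d^{15})}.$$
This is Theorem \ref{ThmShort}.

Next, sum Lemma \ref{PointLemma} over $\sigma\in\CF(T)$. The number of cuspidal representations of $\PGL_n$ with analytic conductor at most $Q$ is $O(Q^{O(1)})$ \cite[Appendix]{BTZ}, so $|\CF(T)|\ll T^{O(1)}$. Theorem \ref{ThmShort} with $M=T^{3/4}$ now gives
$$\sum_{\sigma\in\CF(T)}|L(\tfrac12+it_0,\pi\times\sigma)|^2\ll T^{D-1/(800d^{15})+\eps}\ll T^{D-\delta}.$$
For $n=2$, a Maass form has $|\alpha_\sigma|=t_j$ and a holomorphic form of weight $k$ has $|\alpha_\sigma|=(k-1)/2$. This proves Theorem \ref{ThmMain}. Corollary \ref{Cor} follows by keeping one term and taking $T=2+|t|+|\alpha_\sigma|$.

\appendix

\section{Proof of Lemma \ref{DiffLemma}}\label{App}

We treat $\psi_T$; the other sign is identical. In the enveloping algebra of $\mathfrak{gl}_m$, put $x_{jk}=e_{jk}/T$, and give this generator the weight $j-k+1$. The commutator of two generators of weights $r$ and $r'$ is $T^{-1}$ times a signed sum of generators of weight $r+r'-1$.

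The map $Y\mapsto L_Y$ extends to an anti-homomorphism of the enveloping algebra, so the elements annihilating $W$ form a right ideal. This ideal contains $x_{jk}-2\pi i\,\delta_{k,j+1}$ for $j<k$, and $z-\alpha(z)$ for central $z$. We write $\equiv$ for congruence modulo the right ideal generated by these elements. The lemma is clear for $j<k$, and also for $k\le j<m$.

For $0\le r\le m$, let $\mathcal P_r$ be the class of linear combinations of monomials in the $x_{jk}$ with $k\le j$ in which each monomial has some weight $r'\le r$ and a coefficient $O(\hbar^{r-r'})$. Let $\mathcal Q_r$ be the subclass involving only generators with $k\le j<m$. All these generators have weight at least $1$. We show by induction on $r$ that every element of $\mathcal P_r$ is congruent to an element of $\mathcal Q_r$. Applied to $x_{m,m+1-r}$ for $1\le r\le m$, this proves the lemma.

The case $r=0$ is trivial. In the inductive step it suffices to treat a monomial of weight exactly $r$.

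Suppose first that it has at least two factors. Write it as $Px$, with $x$ a generator of weight $l$, so that $1\le l<r$. By induction, $P\equiv P'\in\mathcal Q_{r-l}$ and $x\equiv P''\in\mathcal Q_l$. Then
$$Px\equiv P'x=xP'+[P',x]\equiv P''P'+[P',x].$$
Here $P''P'\in\mathcal Q_r$ and $[P',x]\in T^{-1}\mathcal P_{r-1}$. Since $T^{-1}\le\hbar$, the inductive hypothesis disposes of the commutator.

The only single generator of weight $r$ that is not already in $\mathcal Q_r$ is $x_{m,m+1-r}$. To treat it, we use the central element
$$z_r=\sum_{j_1,\dots,j_r}x_{j_1j_2}x_{j_2j_3}\cdots x_{j_rj_1}.$$
It is congruent to a scalar of size $O(\hbar^r)$, and each of its monomials has weight $r$. In each monomial, move the factors $x_{jk}$ with $j<k$ to the left. Every commutator produced lowers the weight by one and gains a factor $T^{-1}$. Then replace these factors by $2\pi i$ if their weight is zero, and by $0$ if it is negative. The result is an element of $\mathcal P_r$ congruent to $z_r$.

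In this element, the monomial $x_{m,m+1-r}$ arises only from the $r$ cyclic permutations of
$$x_{m,m+1-r}\,x_{m+1-r,m+2-r}\cdots x_{m-1,m}.$$
Its coefficient is therefore $r(2\pi i)^{r-1}$. All the other monomials have already been treated. Solving for $x_{m,m+1-r}$ completes the induction. \qed

\end{document}
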